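# Todorcevic's Open Coloring Axiom is consistent with an arbitrarily large continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Todorcevic's Open Coloring Axiom does not imply $2^{\aleph_0}=\aleph_2$. If CH holds and $\kappa^{\aleph_1}=\kappa$, then some cofinality-preserving forcing extension satisfies the full axiom together with $2^{\aleph_0}=\kappa$. We also show that the axiom alone implies the conclusion of a theorem of Hart and Kunen: every uncountable subset of $\mathbb R^n$ meets a $C^1$ arc in an uncountable set.

## 1. Introduction

A graph on a space $Z$ is *open* if its edge relation is an open subset of $Z^2$. Todorcevic's Open Coloring Axiom [T] is the following statement.

> **OCA.** Every open graph on a separable metrizable space either is countably chromatic or has an uncountable clique.

It grew out of the coloring axioms of Abraham, Rubin and Shelah [ARS], one of which is now written $\mathrm{OCA}_{\mathrm{ARS}}$. Todorcevic showed that OCA follows from PFA and implies $\mathfrak b=\aleph_2$. The usual consistency proof adds cliques over models of CH, and so gives $2^{\aleph_0}=\aleph_2$. Whether OCA implies $2^{\aleph_0}=\aleph_2$ has been a long-standing problem. The best previous results are these.

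* Moore [M1] proved that OCA and $\mathrm{OCA}_{\mathrm{ARS}}$ together imply $2^{\aleph_0}=\aleph_2$.
* Gilton and Neeman [GN] proved that $\mathrm{OCA}_{\mathrm{ARS}}$ is consistent with $2^{\aleph_0}=\aleph_3$.
* Farah proved that OCA restricted to spaces of size $\aleph_1$ is consistent with an arbitrarily large continuum (unpublished; see [GN]).
* Neeman [N] proved the same for OCA restricted to spaces of size less than the continuum.

We solve the problem for the unrestricted axiom.

**Theorem A.** *Assume CH, and let $\kappa$ be an infinite cardinal with $\kappa^{\aleph_1}=\kappa$. There are a $\sigma$-closed $\aleph_2$-cc poset $\mathbb S$ and an $\mathbb S$-name $\dot P$ for a ccc poset such that $\mathbb S*\dot P$ forces $\mathrm{OCA}+2^{\aleph_0}=\kappa$.*

Over a model of GCH, $\kappa$ can be any cardinal of cofinality at least $\omega_2$, regular or singular. No large cardinals are used. So all consequences of OCA are consistent with an arbitrarily large continuum. One example is the statement that all automorphisms of the Calkin algebra are inner [F].

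Hart and Kunen [HK] proved from PFA, and in fact from $\mathrm{MA}(\aleph_1)+\mathrm{OCA}_{\mathrm{ARS}}$, that every uncountable subset of $\mathbb R^n$ meets a $C^1$ arc in an uncountable set. By Moore's theorem, these hypotheses fail in our model when $\kappa>\aleph_2$. The conclusion nevertheless holds there.

**Theorem B.** *OCA implies that every uncountable subset of $\mathbb R^n$ meets some $C^1$ arc in an uncountable set.*

**Method.** The forcing has $\kappa$ columns. The poset $\mathbb S$ generically fills each column with $\omega_1$ names for vertices of a universal open graph. The poset $P$ then partitions each column into countably many cliques. The names in a column may refer to only $\aleph_1$ earlier columns.

The difficulty is that an uncountably chromatic graph may be large, and each of its pieces of size $\aleph_1$ might be made countably chromatic by the other columns. Proposition 5.1 rules this out. That proposition and the two lemmas of Section 4 are the main new ingredients.

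The remaining ingredients have precedents. Following a countably closed preparation by a ccc iteration in order to enlarge the continuum goes back to [ARS]. Forcing with finite cliques whose vertices avoid closed independent sets is Todorcevic's method [T]. Iterations with restricted memory are due to Shelah, and are used for open colorings in [GN].

Stronger conditions are smaller throughout.

## 2. A universal open graph

Let $\Omega=\mathcal P(\omega\times2)$, and let $L$ be the countable set of finite members of $\Omega$. Call $x,y\in\Omega$ *adjacent*, written $x\mathrel{\#}y$, if there is $(n,i)\in x$ with $(n,1-i)\in y$. A partial function from $\omega$ to $2$ is not adjacent to itself, but other members of $\Omega$ are. For tuples of equal length, $\bar x\mathrel{\#}\bar y$ and $\bar x\subseteq\bar y$ mean that the relation holds in every coordinate.

Let $k\ge1$. A set $R\subseteq L^k$ is *independent* if there are no $\bar a,\bar b\in R$, equal or distinct, with $\bar a\mathrel{\#}\bar b$. Put
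$$[R]=\{\bar x\in\Omega^k:\ \bar a\in R\text{ for every }\bar a\in L^k\text{ with }\bar a\subseteq\bar x\}.$$
Then $[R\cap R']=[R]\cap[R']$. If $R$ is independent, no two members of $[R]$, equal or distinct, are adjacent. Let $R^\circ=R$ if $R$ is independent, and $R^\circ=\emptyset$ otherwise.

Call $X\subseteq\Omega$ *small* if it is covered by countably many sets $[R]$ with $R\subseteq L$ independent.

**Lemma 2.1.** *Suppose that every non-small set of partial functions from $\omega$ to $2$ has an uncountable pairwise adjacent subset. Then OCA holds.*

*Proof.* Write the edge relation of an open graph on a separable metrizable space $Z$ as $\bigcup_n U_n\times V_n$, with $U_n,V_n$ disjoint open sets. Define the partial function
$$\phi(z)=\{(n,0):z\in U_n\}\cup\{(n,1):z\in V_n\}.$$
Then $z,z'$ form an edge exactly when $\phi(z)\mathrel{\#}\phi(z')$. If $\phi[Z]$ is small, the graph is countably chromatic. Otherwise, choose one preimage of each member of an uncountable pairwise adjacent subset of $\phi[Z]$. These preimages form a clique. ∎

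Let $R\subseteq L^k$. If $0<j<k$ and $\bar b\mathrel{\#}\bar b'$ are in $L^{k-j}$, we call
$$R^{\bar b,\bar b'}=\{\bar a\in L^j:\ \bar a^\frown\bar b\in R\text{ and }\bar a^\frown\bar b'\in R\}$$
a *derivative* of $R$. If $0\le j<k$ and $\bar x\in\Omega^j$, put
$$R/\bar x=\{\bar b\in L^{k-j}:\ \bar a^\frown\bar b\in R\text{ for all }\bar a\in L^j\text{ with }\bar a\subseteq\bar x\}.$$
For $j=0$ this is $R$ itself.

**Lemma 2.2.** *Let $R\subseteq L^k$ be independent.*

1. *Every derivative of $R$ is independent.*
2. *$\bar x^\frown\bar y\in[R]$ if and only if $\bar y\in[R/\bar x]$.*
3. *If $\bar x\in\Omega^j$ and $\bar x\notin[R']$ for every derivative $R'\subseteq L^j$ of $R$, then $R/\bar x$ is independent.*

*Proof.* If $\bar a\mathrel{\#}\bar a'$ are in $R^{\bar b,\bar b'}$, then $\bar a^\frown\bar b$ and $\bar a'^\frown\bar b'$ are adjacent members of $R$. This proves (1), and (2) is immediate. In (3) we may assume $j>0$. If $\bar b\mathrel{\#}\bar b'$ are in $R/\bar x$, then $\bar x\in[R^{\bar b,\bar b'}]$. ∎

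## 3. The forcing

Until the end of Section 6, the ground model $V$ satisfies CH and $\kappa^{\aleph_1}=\kappa$. In particular $\operatorname{cf}\kappa>\omega_1$. Fix sets $B_\eta\in[\eta]^{\le\aleph_1}$, for $\eta<\kappa$, such that every subset of $\kappa$ of size at most $\aleph_1$ is contained in some $B_\eta$.

Call $C\subseteq\kappa$ *closed* if $B_\eta\subseteq C$ for all $\eta\in C$. Every ordinal $\gamma\le\kappa$ is closed.

### Patterns, codes and arrays

A *pattern* is a finite partial function $p$ from $\kappa\times\omega_1$ to $\omega\times L$ such that
$$p(\eta,\alpha)=(n,a),\quad p(\eta,\beta)=(n,b),\quad\alpha\ne\beta\quad\Longrightarrow\quad a\mathrel{\#}b.$$
If $p(\eta,\alpha)=(n,a)$, we say that the point $(\eta,\alpha)$ lies in *column* $\eta$ and has *color* $n$ and *label* $a$. Write $q\le p$ if every point of $p$ occurs in $q$ with the same color and with a label containing its label in $p$. For $C\subseteq\kappa$, let $p\restriction C$ be the part of $p$ in the columns belonging to $C$.

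A *code over* $B\subseteq\kappa$ is a countable set $c$ of pairs $(e,j)$, where $e$ is a pattern with columns in $B$ and $j\in\omega\times2$. For a pattern $p$ and a set $G$ of patterns, put
$$c[p]=\{j:\ \text{there is }(e,j)\in c\text{ with }p\le e\},\qquad c[G]=\bigcup_{p\in G}c[p].$$
Thus $c[p]=c[p\restriction B]$, and $q\le p$ implies $c[q]\supseteq c[p]$. Tuples of codes are evaluated coordinatewise.

An *array* $w$ assigns to each $\eta$ in some subset of $\kappa$ a sequence $w_\eta$, of length at most $\omega_1$, of codes over $B_\eta$. Let $P(w)$ be the set of patterns $p$ such that, whenever $p(\eta,\alpha)=(n,a)$, the code $w_\eta(\alpha)$ is defined and
$$a\subseteq w_\eta(\alpha)[p].$$
The following facts are immediate.

* **(P1)** If $C$ is closed and $p\in P(w)$, then $p\restriction C\in P(w)$. If also $q\in P(w)$ and $q\le p\restriction C$, then $(q\restriction C)\cup(p\restriction(\kappa\setminus C))$ belongs to $P(w)$ and extends $p$.
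* **(P2)** If $p,q\in P(w)$ and $p\cup q$ is a pattern, then $p\cup q\in P(w)$.

### The posets

We define $\mathbb S_\gamma$ and $\mathbb Q_\gamma$ by recursion on $\gamma\le\kappa$. Conditions in $\mathbb Q_\gamma$ will be pairs $(s,p)$ with $s\in\mathbb S_\gamma$ and $p$ a pattern. The name $\dot G$ denotes the set of second coordinates of the generic filter. We write $s\Vdash_\gamma\varphi$ for $(s,\emptyset)\Vdash_{\mathbb Q_\gamma}\varphi$.

A name $\dot R$ for a subset of $L^k$ is always taken in the canonical form $\{(\check{\bar a},q):q\Vdash\bar a\in\dot R\}$. A "name for an independent set" is one that every condition forces to be independent.

A *promise at $\eta$* is a triple $(\beta,k,\dot R)$, where $\beta<\omega_1$, $k\ge1$, and $\dot R$ is a $\mathbb Q_\eta$-name for an independent subset of $L^k$. We call $\beta$ its *threshold*. Its *derivatives* are the promises with threshold $\beta$ that name the derivatives of $\dot R$.

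A *tuple from $w_\eta$ above $\beta$* is a tuple $(w_\eta(\alpha_1),\dots,w_\eta(\alpha_k))$ with $\beta\le\alpha_1<\dots<\alpha_k$.

A condition $s\in\mathbb S_\gamma$ is a function on a countable subset of $\gamma$ whose values $s(\eta)=(w^s_\eta,F^s_\eta)$ satisfy the following.

* **(S1)** $w^s_\eta$ is a sequence of codes over $B_\eta$, of length $\ell^s(\eta)<\omega_1$.
* **(S2)** $F^s_\eta$ is a countable set of promises at $\eta$, with thresholds at most $\ell^s(\eta)$, and is closed under derivatives.
* **(S3)** $s\restriction\eta\in\mathbb S_\eta$, and for every $(\beta,k,\dot R)\in F^s_\eta$ and every $k$-tuple $\bar c$ from $w^s_\eta$ above $\beta$,
$$s\restriction\eta\Vdash_\eta\bar c[\dot G]\notin[\dot R].$$

Put $t\le s$ if $\operatorname{dom}t\supseteq\operatorname{dom}s$ and, for each $\eta\in\operatorname{dom}s$, the sequence $w^t_\eta$ extends $w^s_\eta$ and $F^t_\eta\supseteq F^s_\eta$. For $\eta\notin\operatorname{dom}s$ we set $F^s_\eta=\emptyset$. Finally, let
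$$\mathbb Q_\gamma=\{(s,p):s\in\mathbb S_\gamma,\ p\in P(w^s)\},$$
ordered coordinatewise. We omit the subscript $\gamma$ when $\gamma=\kappa$.

Two observations will be used repeatedly. The forcing statement in (S3) persists when $s\restriction\eta$ is strengthened. Also, (S3) is vacuous for a promise whose threshold is $\ell^s(\eta)$.

**Lemma 3.1.**

1. *Let $\eta\le\gamma$ and $(s,p)\in\mathbb Q_\gamma$, and let $(r,q)\le(s\restriction\eta,p\restriction\eta)$ in $\mathbb Q_\eta$. Then*
$$\big(r\cup s\restriction[\eta,\gamma),\ q\cup p\restriction[\eta,\gamma)\big)$$
*is a common extension of $(s,p)$ and $(r,q)$. Hence $\mathbb S_\eta$ and $\mathbb Q_\eta$ are complete suborders of $\mathbb S_\gamma$ and $\mathbb Q_\gamma$.*
2. *$\mathbb S_\gamma$ is $\sigma$-closed. The coordinatewise union of a decreasing $\omega$-sequence is a condition.*
3. *$\mathbb S_\gamma$ is $\aleph_2$-cc.*

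*Proof.* In (1) and (2), verify (S3) by induction on the column, using persistence. In (2), each instance of (S3) already occurs in some term of the sequence. The assertion about patterns in (1) is (P1).

The same induction shows that if $w^s_\eta=w^t_\eta$ for all $\eta\in\operatorname{dom}s\cap\operatorname{dom}t$, then the coordinatewise union of $s$ and $t$ is a condition. By CH, there are only $\aleph_1$ possible values of $w^s_\eta$ for each $\eta$. So (3) follows from CH and the $\Delta$-system lemma for countable sets. ∎

### Adding entries to a column

Let $s\in\mathbb S$ and $(\beta,k,\dot R)\in F^s_\eta$. Let $\bar c$ be a $j$-tuple from $w^s_\eta$ above $\beta$, where $0\le j<k$. We call the $\mathbb Q_\eta$-name for
$$(\dot R/\bar c[\dot G])^\circ$$
an *obligation of $s$ at $\eta$*, of arity $k-j$. A condition has countably many obligations, and each is a name for an independent set.

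**Lemma 3.2.** *Let $\eta\in\operatorname{dom}s$, let $r\le s\restriction\eta$ in $\mathbb S_\eta$, and let $v$ be a countable sequence of codes over $B_\eta$ extending $w^s_\eta$. Suppose that $r\Vdash_\eta\bar d[\dot G]\notin[\dot O]$ whenever $\dot O$ is an obligation of $s$ at $\eta$ and $\bar d$ is a tuple from $v$ above $\ell^s(\eta)$ of the same arity. Then $r\cup\{(\eta,(v,F^s_\eta))\}\in\mathbb S_{\eta+1}$.*

*Proof.* Fix $(\beta,k,\dot R)\in F^s_\eta$. Split a $k$-tuple from $v$ above $\beta$ as $\bar c^\frown\bar d$, where $\bar c$ consists of old entries and $\bar d$ of new ones. If $\bar d$ is empty, use (S3) for $s$. Otherwise, by (S2), (S3) and Lemma 2.2(3), $s\restriction\eta$ forces that $\dot R/\bar c[\dot G]$ is independent, and so equals the corresponding obligation. Now apply Lemma 2.2(2). ∎

The code $\{(\emptyset,(0,0)),(\emptyset,(0,1))\}$ always has a self-adjacent value. By Lemma 3.2, any column can be padded with copies of this code to any greater countable length. We can also add a new column with value $(\emptyset,\emptyset)$. Finally, we can add any promise whose threshold is the current length of its column, together with its iterated derivatives.

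Thus an $\mathbb S$-generic filter $H$ yields an array $w^H$ with $\kappa$ columns, each of length $\omega_1$. Put
$$H_\gamma=H\cap\mathbb S_\gamma,\qquad P_\gamma=P(w^H\restriction\gamma)\in V[H_\gamma],\qquad P=P_\kappa.$$
Then $\mathbb Q_\gamma$ is dense in $\mathbb S_\gamma*\dot P_\gamma$. By (P1), $P_\gamma$ is a complete suborder of $P$.

Given a generic filter $G$ on $P_\gamma$, with $\gamma\ge\eta$, write $y_{\eta\alpha}=w^H_\eta(\alpha)[G]$. This depends only on $G\cap P_\eta$. By (S3), promises are kept:

* **(K)** If a member of $H$ contains the promise $(\beta,k,\dot R)$ at $\eta$, then $(y_{\eta\alpha_1},\dots,y_{\eta\alpha_k})\notin[R]$ whenever $\beta\le\alpha_1<\dots<\alpha_k<\omega_1$. Here $R$ is the value of $\dot R$.

**Lemma 3.3.** *$P$ is ccc in $V[H]$.*

*Proof.* Work in $V[H]$, and prove by induction on $\gamma$ that $P_\gamma$ is ccc. At limit stages, use the $\Delta$-system lemma on the finite sets of columns, together with (P1) and (P2).

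Suppose that $P_\eta$ is ccc, and let $p_\xi\in P_{\eta+1}$ for $\xi<\omega_1$. We may assume that their domains in column $\eta$ form a $\Delta$-system and that the conditions agree on its root. We may also assume that the other points of $p_\xi$ in this column have indices $\alpha^\xi_1<\dots<\alpha^\xi_k$ and values $(n_1,a_1),\dots,(n_k,a_k)$, where $k$ and these values do not depend on $\xi$.

Since $P_\eta$ is ccc, there is a $P_\eta$-generic $G$ over $V[H]$ for which $I=\{\xi:p_\xi\restriction\eta\in G\}$ is uncountable. If $k=0$, any two conditions indexed in $I$ are compatible. Assume $k\ge1$, and put $\bar y^\xi=(y_{\eta\alpha^\xi_1},\dots,y_{\eta\alpha^\xi_k})$.

We claim that $\bar y^\xi\mathrel{\#}\bar y^\zeta$ for some distinct $\xi,\zeta\in I$. Otherwise the set
$$R=\{\bar a\in L^k:\bar a\subseteq\bar y^\xi\text{ for uncountably many }\xi\in I\}$$
is independent, and $\bar y^\xi\in[R]$ for all but countably many $\xi\in I$. By the ccc, $R$ has a countable nice $P_\eta$-name. This name lies in $V$, since $\mathbb S$ is $\sigma$-closed. So $R\in V[H_\eta][G]$, and $R$ is the value of a $\mathbb Q_\eta$-name $\dot R$ for an independent set. By density, some member of $H$ contains a promise $(\beta,k,\dot R)$ at $\eta$. But $\alpha^\xi_1\ge\beta$ for all but countably many $\xi$, contradicting (K).

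Take such $\xi,\zeta$, and take $\bar b\mathrel{\#}\bar b'$ in $L^k$ with $\bar b\subseteq\bar y^\xi$ and $\bar b'\subseteq\bar y^\zeta$. Choose $r\in G$ below $p_\xi\restriction\eta$ and $p_\zeta\restriction\eta$ such that these inclusions already hold when the codes are evaluated at $r$. Enlarge the labels $a_i$ to $a_i\cup b_i$ in $p_\xi$, and to $a_i\cup b_i'$ in $p_\zeta$. The union of the two resulting $\eta$-th columns is a pattern, because $b_i\mathrel{\#}b_i'$, and because $a_i\mathrel{\#}a_j$ whenever $i\ne j$ and $n_i=n_j$. Together with $r$, it gives a common extension of $p_\xi$ and $p_\zeta$. ∎

**Corollary 3.4.** *If $\dot x$ is a $\mathbb Q$-name for a member of $\Omega$, then for densely many $s\in\mathbb S$ there is a code $c$ over $\kappa$ with $s\Vdash\dot x=c[\dot G]$.*

*Proof.* In $V[H]$, for each $j\in\omega\times2$, choose an antichain $A_j$ maximal among the conditions of $P$ that force $j\in\dot x$. The set $c=\{(e,j):e\in A_j\}$ is countable, so it lies in $V$. Clearly $P$ forces $\dot x=c[\dot G]$. ∎

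## 4. Types

A *frame* is a function $\ell$ from a countable subset of $\kappa$ to $\omega_1$. A point $(\eta,\alpha)$ with $\eta\in\operatorname{dom}\ell$ is *old* if $\alpha<\ell(\eta)$, and *new* otherwise.

An *$\ell$-type* is a pair $(e,\Lambda)$, where $e$ is a pattern consisting of old points and $\Lambda$ is a finite subset of $\operatorname{dom}\ell\times\omega\times L$. There are countably many $\ell$-types. The type $\operatorname{tp}_\ell(p)=(e,\Lambda)$ of a pattern $p$ is defined by letting $e$ be the restriction of $p$ to the old points, and
$$\Lambda=\{(\eta,n,a):\ p(\eta,\alpha)=(n,a)\text{ for some new point }(\eta,\alpha)\}.$$
So a type forgets the indices of the new points, and ignores all columns outside $\operatorname{dom}\ell$. For $s\in\mathbb S$, write $\operatorname{tp}_s$ for $\operatorname{tp}_{\ell^s}$.

Two types $(e,\Lambda)$ and $(e',\Lambda')$ *match* if $e=e'$ and
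$$(\eta,n,a)\in\Lambda,\quad(\eta,n,a')\in\Lambda'\quad\Longrightarrow\quad a\mathrel{\#}a'.$$
A set of types is *unmatched* if no two of its members, equal or distinct, match.

A type *lives on* $D\subseteq\kappa$ if all the columns it mentions are in $D$. Unions of types are taken componentwise. Matching is checked column by column, so we have:

* **(M)** Suppose that $\rho,\rho'$ live on one set and $\sigma,\sigma'$ live on a disjoint set. Then $\rho\cup\sigma$ matches $\rho'\cup\sigma'$ if and only if $\rho$ matches $\rho'$ and $\sigma$ matches $\sigma'$.

Let $\Sigma$ be a set of $\ell$-types. In $V[H_\gamma]$, say that $p\in P_\gamma$ is *trapped by $\Sigma$ in $P_\gamma$* if $\operatorname{tp}_\ell(q)\in\Sigma$ for all $q\le p$ in $P_\gamma$. A common extension of a condition trapped by $\Sigma$ and a condition trapped by $\Sigma'$ is trapped by $\Sigma\cap\Sigma'$.

The first lemma says that trapping by an unmatched set can be prevented using only promises about future entries.

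**Lemma 4.1 (Sealing).** *Let $\ell$ be a frame and $\mathcal E$ a countable family of unmatched sets of $\ell$-types. For each $\eta\in\operatorname{dom}\ell$ one can define a countable set $\operatorname{Seal}_\eta(\ell,\mathcal E)$ of promises at $\eta$, closed under derivatives and all with threshold $\ell(\eta)$, so that the following holds.*

*Suppose that $\gamma\le\kappa$, $u\in\mathbb S_\gamma$, and $\operatorname{Seal}_\eta(\ell,\mathcal E)\subseteq F^u_\eta$ for all $\eta\in\gamma\cap\operatorname{dom}\ell$. Then $u$ forces in $\mathbb S_\gamma$ that no condition is trapped in $P_\gamma$ by a member of $\mathcal E$.*

*Proof.* For $\eta\in\operatorname{dom}\ell$, a type $\tau$ living on $\{\eta\}$, and a set $\Sigma$ of types, put
$$\Sigma/_{\!\eta}\,\tau=\{\sigma:\sigma\text{ lives on the columns below }\eta\text{ and }\sigma\cup\tau\in\Sigma\}.$$
If $\Sigma$ is unmatched and $\tau,\tau'$ match, then $(\Sigma/_{\!\eta}\,\tau)\cap(\Sigma/_{\!\eta}\,\tau')$ is unmatched by (M). Close $\mathcal E$ under these countably many operations. The result is a countable family $\mathcal E^*$ of unmatched sets.

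Fix $\eta\in\operatorname{dom}\ell$. Consider data consisting of a set $\Sigma\in\mathcal E^*$, a pattern $e$ of old points in column $\eta$, and a sequence $(n_1,a_1),\dots,(n_k,a_k)$ in $\omega\times L$ with $k\ge1$. For $\bar b\in L^k$, put
$$\tau(\bar b)=\big(e,\{(\eta,n_i,a_i\cup b_i):1\le i\le k\}\big).$$
Let $\dot R$ be the $\mathbb Q_\eta$-name for
$$\{\bar b\in L^k:\text{ some member of }\dot G\text{ is trapped by }\Sigma/_{\!\eta}\,\tau(\bar b)\text{ in }\dot P_\eta\}.\tag{1}$$
Let $\operatorname{Seal}_\eta(\ell,\mathcal E)$ consist of the promises $(\ell(\eta),k,\dot R^\circ)$, for all such data, and their iterated derivatives.

Let $u$ be as in the statement, and let $H_\gamma$ be generic with $u\in H_\gamma$. Suppose the conclusion fails in $V[H_\gamma]$. Take the least $\xi\le\gamma$ such that some $p\in P_\xi$ is trapped in $P_\xi$ by some $\Sigma\in\mathcal E^*$.

The empty type matches itself, so $\xi\ne0$. Nor is $\xi$ a limit, since $p$ would then belong to an earlier $P_{\xi'}$ and be trapped there. So $\xi=\eta+1$.

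If $\eta\notin\operatorname{dom}\ell$, then $p\restriction\eta$ is trapped by $\Sigma$ in $P_\eta$, by (P1). This contradicts minimality. So $\eta\in\operatorname{dom}\ell$. Let $e$ be the old part of $p$ in column $\eta$. If $p$ has no new point in this column, then $\tau=(e,\emptyset)$ matches itself, and $p\restriction\eta$ is trapped in $P_\eta$ by $\Sigma/_{\!\eta}\,\tau\in\mathcal E^*$. This also contradicts minimality.

Let the new points of $p$ in column $\eta$ have indices $\alpha_1<\dots<\alpha_k$ and values $(n_i,a_i)$. Use these data to define $\tau(\bar b)$ and $\dot R$. Let $G$ be $P_\eta$-generic with $p\restriction\eta\in G$, and let $R$ be the value of (1). We claim that
$$\bar y=(y_{\eta\alpha_1},\dots,y_{\eta\alpha_k})\in[R].$$
Let $\bar b\in L^k$ with $\bar b\subseteq\bar y$. Choose $r\le p\restriction\eta$ in $G$ with $b_i\subseteq w^H_\eta(\alpha_i)[r]$ for all $i$. Given any $q\le r$ in $P_\eta$, adjoin to $q$ the $\eta$-th column of $p$, with the labels $a_i$ enlarged to $a_i\cup b_i$. The result is an extension of $p$ in $P_{\eta+1}$. Hence its type $\operatorname{tp}_\ell(q)\cup\tau(\bar b)$ lies in $\Sigma$. So $r$ witnesses $\bar b\in R$, which proves the claim.

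By (K), $\bar y\notin[R^\circ]$. Therefore $R$ is not independent. Choose $\bar b\mathrel{\#}\bar b'$ in $R$. The types $\tau(\bar b)$ and $\tau(\bar b')$ match, because $b_i\mathrel{\#}b_i'$, and because $a_i\mathrel{\#}a_j$ whenever $i\ne j$ and $n_i=n_j$. By (1), some member of $G$ is trapped in $P_\eta$ by
$$\big(\Sigma/_{\!\eta}\,\tau(\bar b)\big)\cap\big(\Sigma/_{\!\eta}\,\tau(\bar b')\big)\in\mathcal E^*.$$
This contradicts the minimality of $\xi$. ∎

The second lemma supplies unmatched sets. Fix a sufficiently large regular $\theta$. A *model* is a countable $M\prec H(\theta)$ containing $\kappa$ and $\langle B_\eta:\eta<\kappa\rangle$, and hence the sequences of posets defined above.

Call $s\in\mathbb S$ *$M$-complete* if it is the coordinatewise union of a decreasing sequence $\langle s_n:n<\omega\rangle$ in $M\cap\mathbb S$ that meets every dense open subset of $\mathbb S$ belonging to $M$. Every member of $M\cap\mathbb S$ has an $M$-complete extension.

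If $s$ is $M$-complete, then $\operatorname{dom}s=M\cap\kappa$ and $\ell^s$ has constant value $M\cap\omega_1$. So the old points for $\ell^s$ are exactly the points in $M$. Each code, promise and obligation of $s$ belongs to $M$.

For $\gamma\le\kappa$ and a statement $\varphi$ of the forcing language of $\mathbb Q_\gamma$, define in $V$
$$\operatorname{Tr}^\gamma_s(\varphi)=\{\operatorname{tp}_s(p):\ (r,p)\in\mathbb Q_\gamma,\ r\le s\restriction\gamma,\ (r,p)\Vdash\varphi\}.$$
If $s\restriction\gamma\in H_\gamma$ and $p\in P_\gamma$ forces $\varphi$ over $V[H_\gamma]$, then $\operatorname{tp}_s(p)\in\operatorname{Tr}^\gamma_s(\varphi)$. We use only statements of the forms $\bar a\in\dot R$ and $\bar c[\dot G]\in[\dot R]$.

**Lemma 4.2 (Traces).** *Let $s$ be $M$-complete and $\gamma\in M\cap(\kappa+1)$. Let $\varphi,\psi$ be such statements, with parameters in $M$. If $s\restriction\gamma\Vdash_\gamma\neg(\varphi\wedge\psi)$, then no member of $\operatorname{Tr}^\gamma_s(\varphi)$ matches a member of $\operatorname{Tr}^\gamma_s(\psi)$.*

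*Proof.* Suppose that $(r,p)\Vdash\varphi$ and $(r',p')\Vdash\psi$, where $r,r'\le s\restriction\gamma$, and that $\operatorname{tp}_s(p)=(e,\Lambda)$ matches $\operatorname{tp}_s(p')=(e,\Lambda')$. Let $E$ be the finite set of columns of $p'$ that belong to $M$.

Call a pattern $q$ a *copy* if $e\subseteq q$ and the following holds: whenever $q(\eta,\alpha)=(n,a)$, with $\eta\in E$ and $(\eta,\alpha)\notin\operatorname{dom}e$, we have $(\eta,n,a)\in\Lambda$. The parameters $e,E,\Lambda$ belong to $M$, and $p$ is a copy. The set
$$D=\{v\in\mathbb S:\text{ for some copy }q,\ (v\restriction\gamma,q)\text{ is in }\mathbb Q_\gamma\text{ and forces }\varphi\}$$
is open and belongs to $M$. It contains $r\cup s\restriction[\gamma,\kappa)$, which extends $s$. Some $s_n$ either belongs to $D$ or has no extension in $D$, and the second alternative is impossible. By elementarity, a copy $q$ witnessing $s_n\in D$ can be chosen in $M$.

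Since $\operatorname{dom}p'\cap M=\operatorname{dom}e$, the union $q\cup p'$ is a function. It is also a pattern. Indeed, suppose that a point of $q\setminus e$ and a point of $p'\setminus e$ have the same column and color. That column is in $E$, so their labels are recorded in $\Lambda$ and $\Lambda'$ respectively. The labels are therefore adjacent.

By (P2), $(r',q\cup p')\in\mathbb Q_\gamma$. It extends both $(s_n\restriction\gamma,q)$ and $(r',p')$, so it forces $\varphi\wedge\psi$. This is a contradiction. ∎

## 5. The amalgamation

**Proposition 5.1.** *Let $\dot X$ be a $\mathbb Q$-name forced to be a non-small subset of $\Omega$. Let $N\prec H(\theta)$ have size $\aleph_1$, be closed under countable sequences, and contain $\kappa$, $\langle B_\eta:\eta<\kappa\rangle$ and $\dot X$. Put $C=N\cap\kappa$.*

*If $M$ is a model and $s$ is $M$-complete, then there are $t,u\in\mathbb S$ and a code $c$ over $C$ such that:*

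1. *$\operatorname{dom}t\subseteq C$ and $t\Vdash c[\dot G]\in\dot X$;*
2. *$u\le s$ and $u\le t$;*
3. *$u\Vdash c[\dot G]\notin[\dot R]$ for every $\mathbb Q$-name $\dot R\in M$ for an independent subset of $L$.*

*Proof.* We have $\omega_1\subseteq N$, so $C$ is closed. Every code over $C$ belongs to $N$.

Put $\delta=M\cap\omega_1$. Split $\ell^s$ into two frames,
$$\ell_0=\ell^s\restriction C,\qquad\ell_1=\ell^s\restriction(\kappa\setminus C).$$
Call their types *inner* and *outer* respectively, and write $\operatorname{tp}_0$ and $\operatorname{tp}_1$. Thus $\operatorname{tp}_s(p)=\operatorname{tp}_0(p)\cup\operatorname{tp}_1(p)$. The frame $\ell_0$ and every set of inner types belong to $N$.

A *task* is a triple $J=(\gamma,k,\dot R)\in M$ such that $\gamma\in C\cup\{\kappa\}$ and $\dot R$ is a $\mathbb Q_\gamma$-name for an independent subset of $L^k$. There are countably many tasks. They include the names in (3), and the obligations of $s$ at columns in $C$.

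We shall replace each task by countably many names in $N$. We then choose $t$ and $c$ inside $N$ so as to avoid the resulting sets, and finally amalgamate $t$ with $s$.

**Step 1: moving the tasks into $N$.** Let $J=(\gamma,k,\dot R)$ be a task and $\sigma$ an outer type. For $\bar a\in L^k$, put
$$\Gamma^J_\sigma(\bar a)=\{\rho:\rho\text{ is an inner type and }\rho\cup\sigma\in\operatorname{Tr}^\gamma_s(\bar a\in\dot R)\}.$$
The function $\Gamma^J_\sigma$ belongs to $N$ by countable closure, even though $J$ and $\sigma$ need not. Let $\dot R^J_\sigma$ be the $\mathbb Q_\gamma$-name for
$$\{\bar a\in L^k:\text{ some member of }\dot G\text{ is trapped by }\Gamma^J_\sigma(\bar a)\text{ in }\dot P_\gamma\},$$
where trapping refers to the frame $\ell_0$. This name is definable from $\gamma$, $\ell_0$, $\Gamma^J_\sigma$ and the forcing. So it belongs to $N$.

**Claim 1.** *Let $s\restriction\gamma\in H_\gamma$, and let $\bar c$ be a $k$-tuple of codes over $C\cap\gamma$. Suppose that $q\in P_\gamma$ forces $\bar c[\dot G]\in[\dot R]$ over $V[H_\gamma]$. Then $q$ forces $\bar c[\dot G]\in[\dot R^J_\sigma]$, where $\sigma=\operatorname{tp}_1(q)$.*

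*Proof.* Let $G$ be $P_\gamma$-generic with $q\in G$, and let $\bar a\in L^k$ with $\bar a\subseteq\bar c[G]$. Choose $p\le q$ in $G$ with $\bar a\subseteq\bar c[p]$. It suffices to show that $p$ is trapped by $\Gamma^J_\sigma(\bar a)$.

Given $p'\le p$ in $P_\gamma$, put
$$q'=(p'\restriction C)\cup(q\restriction(\kappa\setminus C)).$$
By (P1), $q'\in P_\gamma$ and $q'\le q$. Since the codes are over $C$, we have $\bar c[q']=\bar c[p']\supseteq\bar a$. Hence $q'$ forces $\bar a\in\dot R$. Therefore
$$\operatorname{tp}_0(p')\cup\sigma=\operatorname{tp}_s(q')\in\operatorname{Tr}^\gamma_s(\bar a\in\dot R),$$
that is, $\operatorname{tp}_0(p')\in\Gamma^J_\sigma(\bar a)$. ∎

**Step 2: a condition in $N$.** Suppose that the outer types $\sigma,\sigma'$ match and that $\bar a\mathrel{\#}\bar a'$. No condition forces both $\bar a\in\dot R$ and $\bar a'\in\dot R$. By Lemma 4.2 and (M), the set
$$\Gamma^J_\sigma(\bar a)\cap\Gamma^J_{\sigma'}(\bar a')\tag{2}$$
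is unmatched. Let $\mathcal E_0$ be the family of all the sets (2), over all tasks. It is countable and belongs to $N$.

For each task $J$ and each pair of matching outer types $\sigma,\sigma'$, let $\dot I^J_{\sigma,\sigma'}\in N$ be the name for $(\dot R^J_\sigma\cap\dot R^J_{\sigma'})^\circ$.

Define $t_0$ with domain $M\cap C$ as follows. Put $w^{t_0}_\eta=w^s_\eta$. Let $F^{t_0}_\eta$ be the closure under derivatives of the set consisting of

* the promises in $\operatorname{Seal}_\eta(\ell_0,\mathcal E_0)$, and
* the promises $(\delta,k,\dot I^J_{\sigma,\sigma'})$, where $J=(\eta,k,\dot R)$ is a task and $\sigma,\sigma'$ match.

All thresholds equal $\delta$, so (S3) is vacuous and $t_0\in\mathbb S$. By countable closure, $t_0\in N$.

For every task $J=(\gamma,k,\dot R)$ and all matching $\sigma,\sigma'$, we have
$$t_0\restriction\gamma\Vdash_\gamma\ \dot I^J_{\sigma,\sigma'}=\dot R^J_\sigma\cap\dot R^J_{\sigma'}.\tag{3}$$
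Indeed, if the intersection contained $\bar a\mathrel{\#}\bar a'$, then some member of the generic filter on $P_\gamma$ would be trapped by the set (2). Lemma 4.1 excludes this.

**Step 3: choosing $c$ and $t$.** Consider the countable family of names $\dot I^J_{\sigma,\sigma'}$ with $J$ of the form $(\kappa,1,\dot R)$. This family belongs to $N$. Since $\dot X$ is forced to be non-small, the maximal principle and Corollary 3.4 give $t_1\le t_0$ and a code $c$ such that
$$t_1\Vdash c[\dot G]\in\dot X,\qquad t_1\Vdash c[\dot G]\notin[\dot I]\quad\text{for each }\dot I\text{ in this family}.\tag{4}$$
By elementarity, take $t_1,c\in N$. Then $c$ is a code over $C$.

Choose a model $M'\prec N$ containing $t_1$, $c$, and each of the countably many names $\dot R^J_\sigma$. Let $t\le t_1$ be $M'$-complete. Then conclusion (1) holds, and $\operatorname{dom}t\cap\operatorname{dom}s=M\cap C$.

Call a tuple of codes $\bar c$ *relevant* to the task $J=(\gamma,k,\dot R)$ if either

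* $\gamma<\kappa$ and $\bar c$ is a $k$-tuple from $w^t_\gamma$ above $\delta$, or
* $\gamma=\kappa$, $k=1$ and $\bar c=(c)$.

In either case $\gamma,\bar c\in M'$, and the codes in $\bar c$ are over $C\cap\gamma$. Moreover, whenever $\sigma,\sigma'$ match,
$$t\restriction\gamma\Vdash_\gamma\ \bar c[\dot G]\notin[\dot R^J_\sigma]\cap[\dot R^J_{\sigma'}].\tag{5}$$
In the first case this follows from (3) and from (S3) for $t$, since $t$ contains the promises of $t_0$. In the second case it follows from (3) and (4).

**Step 4: amalgamating.** The frames $\ell^t$ and $\ell_1$ have disjoint domains. Let $\ell$ be their union. For each task $J=(\gamma,k,\dot R)$ and each $\bar c$ relevant to $J$, define the set of $\ell$-types
$$\Sigma^J_{\bar c}=\big\{\rho\cup\sigma:\ \sigma\text{ is an outer type and }\rho\in\operatorname{Tr}^\gamma_t\big(\bar c[\dot G]\in[\dot R^J_\sigma]\big)\big\}.$$
This set is unmatched. For if two of its members $\rho\cup\sigma$ and $\rho'\cup\sigma'$ match, then $\sigma$ matches $\sigma'$ and $\rho$ matches $\rho'$. This contradicts (5) and Lemma 4.2, applied to $t$ and $M'$. Let $\mathcal E_1$ be the countable family of all the sets $\Sigma^J_{\bar c}$.

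Define $u$ on $\operatorname{dom}t\cup\operatorname{dom}s$ by
$$w^u_\eta=\begin{cases}w^t_\eta&\text{if }\eta\in\operatorname{dom}t,\\ w^s_\eta&\text{if }\eta\in\operatorname{dom}s\setminus C,\end{cases}\qquad F^u_\eta=F^s_\eta\cup F^t_\eta\cup\operatorname{Seal}_\eta(\ell,\mathcal E_1).$$
Its column lengths are given by $\ell$, and it satisfies (S1) and (S2). We have not yet shown that it satisfies (S3). However, whenever $u\restriction\gamma$ is a condition, it extends both $s\restriction\gamma$ and $t\restriction\gamma$.

**Claim 2.** *Let $\bar c$ be relevant to the task $J=(\gamma,k,\dot R)$. If $u\restriction\gamma\in\mathbb S_\gamma$, then $u\restriction\gamma\Vdash_\gamma\bar c[\dot G]\notin[\dot R]$.*

*Proof.* Otherwise there are a generic $H_\gamma$ containing $u\restriction\gamma$ and a condition $p\in P_\gamma$ that forces $\bar c[\dot G]\in[\dot R]$.

Let $q\le p$ in $P_\gamma$, and put $\sigma=\operatorname{tp}_1(q)$. Since $s\restriction\gamma\in H_\gamma$, Claim 1 shows that $q$ forces $\bar c[\dot G]\in[\dot R^J_\sigma]$. Since $t\restriction\gamma\in H_\gamma$, it follows that
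$$\operatorname{tp}_\ell(q)=\operatorname{tp}_t(q)\cup\sigma\in\Sigma^J_{\bar c}.$$
So $p$ is trapped in $P_\gamma$ by a member of $\mathcal E_1$. This contradicts Lemma 4.1, applied to $u\restriction\gamma$. ∎

We now prove by induction on $\gamma$ that $u\restriction\gamma\in\mathbb S_\gamma$. It is enough to verify (S3) at $\eta\in\operatorname{dom}u$, assuming $u\restriction\eta\in\mathbb S_\eta$.

* For the promises in $\operatorname{Seal}_\eta(\ell,\mathcal E_1)$, (S3) is vacuous.
* For the promises in $F^t_\eta$, it follows from $u\restriction\eta\le t\restriction\eta$ and $w^u_\eta=w^t_\eta$.
* For the promises in $F^s_\eta$ with $\eta\notin C$, it follows from $u\restriction\eta\le s\restriction\eta$ and $w^u_\eta=w^s_\eta$.
* It remains to treat $F^s_\eta$ for $\eta\in M\cap C$. Each obligation $\dot O$ of $s$ at $\eta$, of arity $k$, gives a task $(\eta,k,\dot O)$. Every $k$-tuple from $w^t_\eta$ above $\delta$ is relevant to that task. So Claim 2 verifies the hypothesis of Lemma 3.2, with $r=u\restriction\eta$ and $v=w^t_\eta$. That lemma gives (S3) for $F^s_\eta$.

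Thus $u\in\mathbb S$ and $u\le s,t$. The last conclusion of the proposition is Claim 2 with $\gamma=\kappa$. ∎

## 6. Proof of Theorem A

By Lemmas 3.1 and 3.3, $\mathbb S$ is $\sigma$-closed and $\aleph_2$-cc, and $P$ is ccc in $V[H]$. Hence all cofinalities are preserved. Let $G$ be $P$-generic over $V[H]$.

**The continuum.** Any missing point can be added to a condition of $P$, with an unused color and the empty label. So $G$ assigns a color to every point of $\kappa\times\omega_1$. Let $g_\eta(m)$ be the color of $(\eta,m)$, for $m<\omega$. By the same density argument, the functions $g_\eta\in\omega^\omega$ are pairwise distinct.

By Corollary 3.4, every member of $\Omega$ in $V[H][G]$ is $c[G]$ for some code $c\in V$. There are $\kappa^{\aleph_0}=\kappa$ such codes. Therefore $2^{\aleph_0}=\kappa$.

**OCA.** Let $X\in V[H][G]$ be a non-small set of partial functions. It has a name $\dot X$ that every condition forces to be a non-small set of partial functions: where a given name fails to be such a set, replace its value by the non-small set $2^\omega$.

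By CH, there is $N$ as in Proposition 5.1. Put $C=N\cap\kappa$, and choose $\eta$ with $C\subseteq B_\eta$. In particular $C\subseteq\eta$. We claim that for every $\beta<\omega_1$ the set
$$D_\beta=\{r\in\mathbb S:\ \eta\in\operatorname{dom}r\text{ and, for some }\alpha\in[\beta,\ell^r(\eta)),\ r\Vdash w^r_\eta(\alpha)[\dot G]\in\dot X\}$$
is dense.

Given $r_0\in\mathbb S$, choose a model $M$ containing $r_0,\eta,\beta$, and an $M$-complete $s\le r_0$. Let $t,u,c$ be given by Proposition 5.1.

Every obligation $\dot O$ of $s$ at $\eta$ of arity one belongs to $M$, and can be regarded as a $\mathbb Q$-name. So $u\Vdash c[\dot G]\notin[\dot O]$. Both $c[\dot G]$ and $\dot O$ depend only on the $\mathbb Q_\eta$-generic filter. By Lemma 3.1(1),
$$u\restriction\eta\Vdash_\eta c[\dot G]\notin[\dot O].$$
Since $c$ is a code over $B_\eta$, Lemmas 3.2 and 3.1(1) show that
$$r=(u\restriction\eta)\ \cup\ \{(\eta,({w^s_\eta}^\frown\langle c\rangle,F^s_\eta))\}\ \cup\ (s\restriction(\eta,\kappa))$$
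is a condition extending $s$. It also extends $t$, because $\operatorname{dom}t\subseteq\eta$. Hence $r\Vdash c[\dot G]\in\dot X$. The entry $c$ has index $M\cap\omega_1>\beta$, so $r\in D_\beta$. This proves the claim.

Consequently $y_{\eta\alpha}\in X$ for uncountably many $\alpha$. Uncountably many of these points $(\eta,\alpha)$ receive the same color. Any two of them have adjacent labels in some member of $G$, and labels are subsets of the corresponding $y_{\eta\alpha}$. So these $y_{\eta\alpha}$ are pairwise adjacent. They are distinct, since no partial function is adjacent to itself. By Lemma 2.1, OCA holds in $V[H][G]$. ∎

## 7. Proof of Theorem B

As in [HK], a $C^1$ arc is the image of a compact interval under an injective $C^1$ map whose derivative never vanishes. The auxiliary coordinate in the next proof is similar in spirit to the one in Moore's derivation of $\mathrm{OCA}_\infty$ from OCA [M2].

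**Lemma 7.1.** *Assume OCA. Let $(E,d)$ be an uncountable separable metric space and $(K,d_K)$ a compact metric space. Let $g(x,y)\in K$ be a continuous symmetric function of distinct $x,y\in E$. Then there are an uncountable $T\subseteq E$, a function $h:T\to K$, and $f\in\omega^\omega$ such that, for all $m$ and all distinct $x,y\in T$,*
$$d(x,y)\le2^{-f(m)}\ \Longrightarrow\ d_K(g(x,y),h(x))<2^{-m}.$$

*Proof.* Let $W$ be the space of strictly increasing members of $\omega^\omega$. Join $(x,v,f)$ and $(x',v',f')$ in $E\times K\times W$ by an edge if $x\ne x'$ and, for every $m$,
$$d(x,x')\le2^{-f(m)}\ \Longrightarrow\ d_K(g(x,x'),v)<2^{-m},$$
and the same holds with $v',f'$ in place of $v,f$. Each implication is an open condition. Since $f(m),f'(m)\ge m$, all but finitely many of them are vacuous throughout a neighborhood of any pair with $x\ne x'$. So the graph is open.

Suppose that its vertex set is the union of sets $Z_j$, for $j<\omega$, none containing an edge. The space $W$ is not a countable union of pointwise bounded sets. So for each $(x,v)$ there are $j,m$ such that
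$$\{f(m):(x,v,f)\in Z_j\}\text{ is unbounded}.$$
Choose also a neighborhood $U$ of $v$ of diameter less than $2^{-m}$, from a fixed countable base of $K$. For each $x$, finitely many of these sets $U$ cover $K$. Assign to $x$ the corresponding finite set of triples $(j,m,U)$.

Two distinct points $x,x'$ are assigned the same set. Take a triple $(j,m,U)$ in it with $g(x,x')\in U$. There are vertices $(x,v,f)$ and $(x',v',f')$ in $Z_j$ with $v,v'\in U$ and with $2^{-f(m)},2^{-f'(m)}<d(x,x')$. The implications with index at least $m$ are then vacuous, and those with smaller index have true conclusions. So these two vertices form an edge, a contradiction.

By OCA there is a clique $\{(x,h(x),f_x):x\in T\}$ with $|T|=\aleph_1$. OCA implies $\mathfrak b>\aleph_1$ [T]. So, after passing to an uncountable subset of $T$, a single $f$ bounds all the $f_x$ everywhere. This $f$ is as required. ∎

*Proof of Theorem B.* The case $n=1$ is trivial. Let $n\ge2$, and let $E\subseteq\mathbb R^n$ be uncountable. Apply Lemma 7.1 with $K$ the real projective space and $g(x,y)$ the direction of the line through $x$ and $y$.

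Shrink $T$ to an uncountable set such that both $T$ and $h[T]$ have sufficiently small diameter. All secants of $T$ then make an angle less than $\pi/4$ with one fixed line. After a rotation, $T$ is the graph of a $1$-Lipschitz map $F:D\to\mathbb R^{n-1}$, where $D\subseteq\mathbb R$ is bounded. Removing countably many points, we may assume that $D$ has no isolated points.

By Lemma 7.1 and the symmetry of $g$, the function $h$ is uniformly continuous. It follows that for each $\varepsilon>0$ there is $\delta>0$ such that, on any subset of $D$ of diameter less than $\delta$, all difference quotients of $F$ are within $\varepsilon$ of one another. This property passes to the continuous extension of $F$ to $\overline D$. Hence the difference quotient of that extension extends continuously to $\overline D\times\overline D$.

Apply the $C^1$ case of Whitney's extension theorem (see [HK, Lemma 2.3]) to each coordinate. It extends $F$ to a $C^1$ map on $\mathbb R$. The graph of this map over a compact interval containing $D$ is a $C^1$ arc containing $T$. ∎

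We do not claim that $\mathrm{MA}(\aleph_1)$ holds in the model of Theorem A. Whether $\mathrm{OCA}+\mathrm{MA}(\aleph_1)$ is consistent with $2^{\aleph_0}>\aleph_2$ is not settled here.
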